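# Non-uniqueness below the energy space for the periodic Majda–Biello system

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every rational $\alpha\in(0,4]\setminus\{\frac14,1\}$, the least Sobolev index at which the periodic Majda–Biello system is well-posed is exactly $1$. Solutions are unique in $L^\infty_tH^1$. Below $H^1$, a dense set of data with a resonant mean have a continuum of solutions. These solutions are Hölder continuous in $x$ with every exponent below $1$, conserve $L^2$, and are limits of smooth solutions. The proof shows that a high-frequency wave triad acts on lower frequencies as a time-dependent shift of the mean.

## 1. Introduction

The Majda–Biello system [1] for real $u,v$ on $\mathbb T=\mathbb R/2\pi\mathbb Z$ is
$$u_t+u_{xxx}+vv_x=0,\qquad v_t+\alpha v_{xxx}+(uv)_x=0.\tag{1}$$
We work in the resonant range $\alpha\in(0,4]\setminus\{1\}$. Smooth solutions conserve the means, $\int(u^2+v^2)$, and the energy $\int(u_x^2+\alpha v_x^2-uv^2)$. Write $H^s$ for $H^s\times H^s$, and $H^s_\beta$ for the subset where $u$ has mean $\beta$. Put $R_\alpha=\sqrt{12/\alpha-3}$.

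### Previous results

- Oh [2] proved local well-posedness in $H^s_0$ above a Diophantine threshold in $[\frac12,1]$. It equals $\frac12$ for almost every $\alpha$, and $1$ when $R_\alpha\in\mathbb Q$. Below it the solution map is not $C^3$. Yang and Zhang [3] treated general coupled KdV systems.
- Wang and Yang [4] found the corresponding threshold in $H^s_\beta$. They showed that the mean shifts the resonance function and can lower the threshold from $1$ to $\frac12$.
- Improving on Oh [5], Wang and Yang [6] proved global well-posedness in $H^s_0$ throughout Oh's local range.

These thresholds are sharp for *smoothness* of the solution map. They leave open whether uniqueness and continuous dependence persist below them. For periodic KdV they do: the smoothness threshold is $-\frac12$, but the equation is well-posed in $H^{-1}$ [7].

To my knowledge, no failure of uniqueness or continuity was known for (1) at any $s\ge0$. The known non-uniqueness results for KdV-type equations [8, 9] concern solutions too rough for the nonlinearity to be integrable.

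### New results

Let $Q(a,b)=\alpha(a^2-ab+b^2)-(a+b)^2$. For rational $\alpha$, define the set of *resonant means*
$$\mathcal B_\alpha=\{0\}\ \text{ if }R_\alpha\in\mathbb Q,\qquad \mathcal B_\alpha=Q(\mathbb Z^2\setminus\{0\})\ \text{ otherwise}.$$

**Theorem 1.** Let $\alpha\in(0,4]\setminus\{\frac14,1\}$ be rational and let $\beta\in\mathcal B_\alpha$. There is a set of data, dense in $H^s_\beta$ for every $s<1$, such that each datum has a continuum of distinct solutions on $[0,T]$ for every small $T>0$. These solutions lie in $C([0,T];H^s\cap C^s)$ for all $0<s<1$. Each is a limit in these spaces of smooth solutions with mean $\beta$.

**Theorem 2.** Let $\alpha\in(0,4]\setminus\{1\}$ be rational. Distributional solutions are unique in $L^\infty_tH^1$, and (1) is globally well-posed in $H^1$. If $Q=\beta$ has finitely many integer solutions, then solutions are unique in $L^\infty_tH^s_\beta$ for every $s>\frac12$.

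**Corollary 3.** Let $\alpha$ be as in Theorem 1.

1. The system is well-posed in $H^1$. For every $s<1$, uniqueness fails in $C_tH^s$, and the smooth solution map has no continuous extension to $H^s$, even with values in $C_t\mathcal D'$.
2. If $R_\alpha\in\mathbb Q$, the same holds in $H^s_0$. This covers every $\alpha\ne1$ with $R_\alpha\in\mathbb Q$, including $\alpha=4$.
3. If $\alpha<4$ and $\frac12<s<1$, uniqueness holds in $C_tH^s_\beta$ if and only if $\beta\notin\mathcal B_\alpha$.

I do not treat irrational $\alpha$, or $\alpha=4$ with $\beta=3m^2\neq0$. At $\alpha=\frac14$ a coefficient in Lemma 9 vanishes, and non-uniqueness remains open.

### The idea

The starting point is the observation of [4] that the mean changes the resonance condition to $Q(a,b)=\beta$. We use it twice.

First, $\beta\in\mathcal B_\alpha$ gives infinitely many exactly resonant triads. We put a sparse sequence of them on the stable manifolds of their unstable equilibria.

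Second, each triad acts on lower frequencies by replacing $\beta$ with $\beta+g(t)$, where $g$ depends on the state of the triad. If one triad leaves its equilibrium, $g$ changes. This detunes the next lower triad and knocks it off its stable manifold. The resulting cascade arrives from infinite frequency in arbitrarily short time.

Lacunary data in which each scale controls the next lower one were used for Navier–Stokes by Palasek and Coiculescu [10, 11]. Deriving non-uniqueness from instability is the idea of Jia and Šverák [12]. I also use normal forms [13, 14], the decay instability of a triad [15], and arguments of Lyapunov–Perron and Melnikov type. Different weights for $u$ and $v$, as in Lemma 5, appear in [16].

## 2. Normal form and uniqueness

In this section $\alpha$ is rational and $\beta$ is arbitrary. Subtract $\beta$ from $u$. The *modes* are $(u,k)$ with $k\neq0$, and $(v,k)$. We count conjugate modes as one. Let $w$ be the vector of Fourier coefficients. We write $\|\cdot\|$, $\|\cdot\|_1$, $\|\cdot\|_\infty$ for the $\ell^2,\ell^1,\ell^\infty$ norms, and $P_{\ge K}$ etc. for sharp frequency projections.

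System (1) becomes
$$(\partial_t-i\omega)w=\mathcal N(w,w):=-ik\left(\tfrac12v*v,\ u*v\right),$$
where $\omega(u,k)=k^3$ and $\omega(v,k)=\alpha k^3-\beta k$. All bilinear maps are taken symmetric.

A *triad* is a pair $(a,b)$ with $n=a+b\ne0$, up to order and overall sign. It consists of the modes $(v,a),(v,b),(u,n)$ and has *size* $K=\max(|a|,|b|,|n|)$. Each monomial of $\mathcal N$ belongs to a triad. Its phase, meaning the sum of $\omega$ over the inputs minus $\omega$ of the output, is
$$\pm n\,(Q(a,b)-\beta).$$

Call a triad *balanced* if $\min(|a|,|b|,|n|)\ge\delta K$. Since $Q(1,0)=\alpha-1$ and $Q(1,-1)=3\alpha$ are nonzero, we can fix $\delta$ so that large unbalanced triads have phase of modulus $\gtrsim K^2$. The values of $Q$ are discrete, so either $Q=\beta$ (the triad is *resonant*) or $|Q-\beta|\gtrsim1$.

For large $K_0$, split $\mathcal N=\mathcal N_0+\mathcal N_1+\mathcal N_2+R$. Here $\mathcal N_0$ contains the triads with $K<K_0$. Among the others, $\mathcal N_1$ contains the unbalanced ones, $\mathcal N_2$ the balanced non-resonant ones, and $R$ the resonant ones.

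Each $u$-mode lies in at most one resonant triad, and each $v$-mode in at most two. Hence
$$\|R(f,g)\|\lesssim\|f\|\,\|kg\|_\infty.\tag{2}$$

Label the positive frequencies of a resonant triad so that $k_0=k_1+k_2$, and call the amplitudes $x_0,x_1,x_2$. The triad's contribution to $\dot y=R(y,y)$ is
$$\dot x_0=-ik_0x_1x_2,\qquad\dot x_1=-ik_1x_0\bar x_2,\qquad\dot x_2=-ik_2x_0\bar x_1.\tag{3}$$
If $a=b$, then $x_1=x_2$ is one mode and the first equation has a factor $\frac12$. The Manley–Rowe relations follow: the contributions to
$$\partial_t|u_n|^2,\ \partial_t|v_a|^2,\ \partial_t|v_b|^2\quad\text{are in the ratio}\quad n:-a:-b.\tag{4}$$
When $a=b$, the last two are added.

For $l=1,2$, obtain $B_l$ from $\mathcal N_l$ by dividing each coefficient by $i$ times its phase. The coefficients of $B_1$ are $O(1/K)$, and those of $B_2$ are $O(1/|Q-\beta|)$.

If one of $a,b,n$ is fixed, $Q$ is a quadratic in the remaining variable with leading coefficient $\alpha-1$ or $3\alpha$. So the sum of $1/|Q-\beta|$ over non-resonant values of that variable is uniformly bounded. Schur's test gives
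$$\|B_2(f,g)\|\lesssim\|f\|\,\|g\|_\infty.\tag{5}$$
Both (2) and (5) hold with the coefficients replaced by their moduli. Define
$$z=w-B_1(w,w),\qquad Y(w)=z-B_2(z,z),\qquad y=e^{-i\omega t}Y(w).$$

Fix $p=10^5$. A *weight* is an even function $m:\mathbb Z\to[0,\infty)$ with $m(k+l)\le2^p(m(k)+m(l))$.

**Lemma 4.** If $(\partial_t-i\omega)w=\mathcal N(w,w)+F$, then
$$\dot y=R(y,y)+e^{-i\omega t}\big(G(w)+Y'(w)F\big).\tag{6}$$
Here $G$ is a finite sum of multilinear convolution operators of two types:

- **(I)** operators with bounded coefficients;
- **(II)** operators of degree at least three in which all frequencies are comparable, and whose part at dyadic frequency $K$ has norm $\lesssim K\prod\|P_{\sim K}f_i\|$.

Fix $\sigma\in(\frac12,1]$ and $M$, and take $K_0$ large. On the ball $\|w\|_{H^\sigma}\le M$, for every weight $m$,
$$\|m(z-w)\|+\|m(Y(w)-w)\|\le\tfrac12\|mw\|,\qquad\|mG(w)\|\lesssim\|mw\|.\tag{7}$$
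On this ball, $Y-\mathrm{id}$ is $\frac12$-Lipschitz and $G$ is Lipschitz in $\ell^2$.

*Proof.* The term $Y'(w)F$ comes from the chain rule, so take $F=0$. Put $\mathcal N_b=\mathcal N_2+R$. Then $(\partial_t-i\omega)z=\mathcal N_b(z,z)+G_1$, where
$$G_1=\mathcal N_0(w,w)-2B_1(w,\mathcal N(w,w))+\mathcal N_b(B_1(w,w),w+z).$$
Since $R$ commutes with the linear flow, (6) holds with
$$G=G_1-2B_2(z,G_1)-2B_2(z,\mathcal N_b(z,z))+R\big(B_2(z,z),2z-B_2(z,z)\big).$$
Substitute $z=w-B_1(w,w)$. In every term containing $B_1$, its factor $1/K$ cancels the one derivative. These terms and those containing $\mathcal N_0$ have type (I). The rest have type (II), by (2), (5) and $\|f*g\|_\infty\le\|f\|\|g\|$.

For each choice of $i$, both types are bounded in $\ell^2$ by $C\|f_i\|\prod_{l\ne i}\|f_l\|_{H^\sigma}$. This follows from Young's inequality for (I), and from $1-2\sigma<0$ for (II). The same bound holds for $B_1$ and $B_2$ with constant $O(K_0^{-1/2})$. Distributing the weight among the inputs gives (7). The Lipschitz bounds follow from multilinearity. ∎

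The nonlinearity of (1) is symmetric hyperbolic. So the classical energy method gives smooth solutions, depending continuously on the data, for as long as the $H^2$ norm stays bounded.

**Lemma 5.** Smooth solutions with $\|w(0)\|_{H^\sigma}\le M_0$ exist on an interval $[0,T_0]$, with $T_0=T_0(\alpha,\beta,\sigma,M_0)$. On it, $\|mw(t)\|\lesssim\|mw(0)\|$ for every weight that is nondecreasing in $|k|$.

*Proof.* If $(u,n)$ lies in a triad $(a,b)$ of $R$, set
$$m_*(u,n)^2=\frac{a\,m(a)^2+b\,m(b)^2}{n}.$$
Set $m_*=m$ on all other modes. If $ab>0$, the quotient is a convex combination of $m(a)^2$ and $m(b)^2$. If $ab<0$ and $|a|>|b|$, it lies between $m(a)^2$ and $\delta^{-1}m(a)^2$. Thus $m_*\approx m$, uniformly in $K_0$.

By (4), $R$ does not contribute to $\partial_t\|m_*y\|^2$. By (7), this derivative is $O(\|m_*y\|^2)$ while $\|w\|_{H^\sigma}\le M$. Take $M$ to be a large multiple of $M_0$, and apply a continuity argument with $m=\langle k\rangle^\sigma$. The choice $m=\langle k\rangle^2$ gives existence up to $T_0$. ∎

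**Proof of Theorem 2.** Let $w\in L^\infty_tH^\sigma$ be a solution. Its coefficients are Lipschitz in time. The series for each coefficient of $Y(w)$, and its termwise derivative, converge absolutely with bounded sums. So (6) holds with $F=0$.

For two solutions with the same datum, (2) and Lemma 4 give
$$\|y-\tilde y\|(t)\lesssim\int_0^t\big(1+\|k(y+\tilde y)\|_\infty\big)\|y-\tilde y\|\,dt'.$$
For $\sigma=1$ the bracket is bounded. If $Q=\beta$ has finitely many solutions, then $R=0$ for large $K_0$, and the bracket can be replaced by $1$. Gronwall's inequality gives both uniqueness statements.

Smooth solutions are global by Lemma 5 and the conservation laws. Now take solutions that obey the conservation laws and whose data converge in $H^1$. They are bounded in $L^\infty_tH^1$. By compactness and uniqueness they converge in $C_tH^{3/4}$, locally in time, to a solution with the limiting datum. Its energy does not exceed the initial energy, and so is conserved, by time reversal and uniqueness. Convergence of the energies then gives convergence in $C_tH^1$. This proves existence and continuous dependence. ∎

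## 3. The data

Write
$$Q=(\alpha-1)(a-\rho b)(a-b/\rho),\qquad\rho+\rho^{-1}=\kappa:=\frac{\alpha+2}{\alpha-1},\qquad|\rho|\ge1.$$
Then $\rho<-1$ for $\alpha<1$, $\rho>1$ for $1<\alpha<4$, and $\rho=1$ for $\alpha=4$. Since $\kappa^2-4=\alpha^2R_\alpha^2/(\alpha-1)^2$, the number $\rho$ is rational exactly when $R_\alpha$ is.

If $\rho\ne1$ is rational and $\beta\ne0$, the factorisation shows that $Q=\beta$ has finitely many solutions. Thus Corollary 3 follows from the two theorems.

From now on, $\alpha$ and $\beta$ are as in Theorem 1. For all large $X$ there is a resonant triad with $|b|\le a\in[X,CX]$. For rational $\rho$, take multiples of one solution. For irrational $\rho$, apply to one solution the powers of a hyperbolic automorph of $Q$, which exists by Pell's equation. Every large resonant triad with $|a|\ge|b|$ satisfies $a=\rho b+O(1/|a|)$, and the error is zero if $\rho$ is rational.

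### Parameters

Fix $\sigma=\frac34$, $\theta=\frac1{100}$ and $\varepsilon=10^{-3}$. Put $\gamma_j=\exp((1+\theta/2)^j)$. For large $j$, choose a resonant triad, called *triad $j$*, with $|b|\le a=N_j$ and $\log N_j=\gamma_j^{\theta/10}+O(1)$. Set
$$A_j=\gamma_j/N_j,\qquad t_j=\gamma_j^{\theta/8-1},\qquad I_j=[0,\gamma_j^{\theta-1}].$$
As $j\to\infty$,
$$\begin{gathered}\gamma_j=N_j^{o(1)},\qquad N_j=N_{j+1}^{o(1)},\qquad\log N_{j+1}=o(\gamma_jt_j),\\ t_{j+1}=o(1/\gamma_j),\qquad t_j\in I_j\cap I_{j+1}.\end{gathered}\tag{8}$$
We drop the index $j$ when it is fixed.

### Coordinates on triad $j$

Call $x_0$ in (3) the *pump*, and $x_1,x_2$ the *daughters*. We order $(x_0,x_1,x_2)$ as $(u_n,v_a,v_b)$ if $\alpha>1$, and as $(v_a,u_n,v_{|b|})$ if $\alpha<1$.

Let $\Pi$ be the state with $x_0=i\gamma/\sqrt{k_1k_2}$ and all other modes zero. Then $\|\Pi\|\approx A$ and $R(\Pi,\Pi)=0$. Define the real-linear functionals
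$$X=\frac{x_0}{x_0(\Pi)},\qquad\zeta_l=\frac{x_l}A\sqrt{\frac N{k_l}}\quad(l=1,2),\qquad\zeta^\pm=\zeta_1\pm\bar\zeta_2.$$
In the time $\tau=\gamma t$, (3) gives $\partial_\tau\zeta_1=X\bar\zeta_2$ and $\partial_\tau\zeta_2=X\bar\zeta_1$. Hence
$$\partial_\tau\zeta^+=(\operatorname{Re}X)\zeta^+-i(\operatorname{Im}X)\zeta^-.\tag{9}$$

The linearisation $\mathcal L=2\gamma^{-1}R(\Pi,\cdot)$ multiplies $\zeta^\pm$ by $\pm1$. If the pump lies in a second resonant triad, it is not the highest mode of that triad. By (3), the flow of $\mathcal L$ then conserves $\sum|x_l|^2/k_l$ over the other two modes of that triad. On all remaining modes $\mathcal L$ vanishes.

So the flow of $\mathcal L$ conserves a Hilbert norm $|\cdot|_0\approx\|\cdot\|/A$ on the non-daughter modes. Put $|f|_\perp^2=|\zeta^-(f)|^2+|f|_0^2$.

### Admissible solutions

Let $\psi_j(\lambda)$ be supported on triad $j$, with
$$X=1,\qquad\zeta^-=i\gamma^{-1/2},\qquad\zeta^+=\lambda,\qquad|\lambda|\le\gamma^{-1/2}.$$
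Here $\lambda$ is real if $\alpha=4$, and complex otherwise.

Fix any pair $w_*$ of real trigonometric polynomials whose $u$-component has mean zero. A solution is *admissible* if
$$w(0)=w_*+\sum_{j=j_0}^Jc_j\psi_j(\lambda_j),\qquad0\le c_j\le1.$$
We always take $j_0$ large. Constants and $o(1)$ terms may depend on $\alpha,\beta,w_*$, but are uniform in $j_0,J,c_j,\lambda_j$.

By Lemma 5, admissible solutions are uniformly bounded in each $H^s$, $s<1$, on a common interval $[0,T_0]$. Let $E(K)$ be the supremum over $[0,T_0]$ of the sum of the norms of $P_{\ge K}$ applied to $w,z,y$ and $G(w)$. The weight $\min(1,|k|/K)^p$ gives
$$E(K)\lesssim K^{-p}+\sum_ic_iA_i\min(1,N_i/K)^p.\tag{10}$$
At level $j$ this implies
$$E(K)\lesssim A\min(1,N/K)^2\qquad(N^{\varepsilon/2}\lesssim K\lesssim N^{100}),\tag{11}$$
$$\|P_{\ge N/\gamma}(Y(w)-w)\|\lesssim A^2.\tag{12}$$
For (12), use (5) and note that $B_1$ has coefficients $O(\gamma/N)=O(A)$ at these outputs. Finally, by the $H^{3/4}$ bound, triads of size above $N^{100}$ contribute $O(N^{-50})$ to $R(y,y)$.

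## 4. Localisation in frequency

Fix $j$, and put $\Lambda=N^\varepsilon$ and $H=N^{1-2\varepsilon}$. Call $[N\gamma^{-\theta},N\gamma^\theta]$ the *band*.

A resonant triad is *listed* if it is joined to triad $j$ by a sequence of resonant triads, all with size in the band, in which consecutive triads share a mode. Let $\Gamma$ be the set of modes of listed triads, and let $w^\Gamma$ be the restriction of $w$ to $\Gamma$.

**Lemma 6.** The set $\Gamma$ has $O(\log\gamma)$ elements. An unlisted resonant triad has at most one mode in $\Gamma$, and none if its size is in the band. A sum of at most $\Lambda$ frequencies of $\Gamma$, with any signs, is either zero or larger than $3H$ in modulus.

*Proof.* Two resonant triads sharing a mode can be written $(c,c')$ and $(c,c'')$, where $c'+c''=\kappa c$, $c'=\rho c+o(1)$ and $c''=c/\rho+o(1)$. This cannot happen if $\alpha=4$. So the listed triads form a chain with geometrically increasing sizes. This gives the first two claims.

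By the recursion, each sum in question equals $(xa+x'b)/d$ with integers $|x|,|x'|\le\Lambda\gamma^C$ and $1\le d\le\gamma^C$. If $\rho$ is rational, $xa+x'b=b(x\rho+x')$ is zero or of modulus $\gtrsim N$. Otherwise $\rho$ is a quadratic irrational. Then $|x\rho+x'|\gtrsim(\Lambda\gamma^C)^{-1}$ unless $x=x'=0$, and $xa+x'b=b(x\rho+x')+o(1)$. In both cases a nonzero sum has modulus at least $N^{1-\varepsilon-o(1)}$. ∎

**Lemma 7.** On $I_j$, every admissible solution satisfies

- **(a)** $\|P_{\ge\Lambda}(w-w^\Gamma)\|\le N^{-2+o(1)}$;
- **(b)** $\|P_{\Lambda/2\le|k|\le2H}\,w\|\lesssim N^{-10}$.

If the band is replaced by $[N/\gamma,N\gamma]$, then (a) holds on all of $[0,T_0]$.

*Proof.* (a) Put $r=w-w^\Gamma$, $m=\min(1,|k|/\Lambda)^p$ and $Z=\|m1_{\Gamma^c}y\|$. By (11), $\|w^\Gamma\|_1\le N^{-1+o(1)}$.

The bound on the coefficients of $B_1$ gives $z(w)-z(r)=w^\Gamma+O(N^{-2+o(1)})$. Then (5) and (11) give $Y(w)-Y(r)=w^\Gamma+O(N^{-2+o(1)})$. Applying (7) to $r$, we obtain
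$$\|mr\|\le2Z+N^{-2+o(1)},\qquad Z(0)\le N^{-2+o(1)}.$$

We estimate the right side of (6) off $\Gamma$, with weight $m$. Only unlisted triads contribute to $R$.

- Sizes below $\Lambda^{1/2}$ or above $N^{100}$ contribute $O(N^{-10})$.
- Other sizes outside the band contribute $O(\gamma^{1-\theta}Z)$. Indeed, both inputs satisfy $K|y|\lesssim\gamma^{1-\theta}$ by (11), and at least one lies outside $\Gamma$.
- Sizes in the band contribute at most $N^{1+o(1)}Z^2$.

Next, $\|mG(r)\|\lesssim\|mr\|$. Every term of $G(w)-G(r)$ has an input $w^\Gamma$. Those of type (II) are at most $N^{1+o(1)}A^3=N^{-2+o(1)}$. Those of type (I) with a second input above frequency $\Lambda$ are $O(\|w^\Gamma\|_1A)=N^{-2+o(1)}$.

The remaining terms have type (I), one input in $\Gamma$, and all other inputs at frequency at most $\Lambda$. The output is not in $\Gamma$, so it is a different mode from the high input. If these two modes belong to the same component, their values of $\omega$ differ by at least $N^{2-o(1)}$. Otherwise they differ by at least $N^{3-o(1)}$. The low inputs add only $O(\Lambda^3)$ to the phase.

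The time derivative of $e^{-i\omega t}w$ has norm at most $N^{o(1)}$ on $\Gamma$, and $\ell^1$ norm $O(\Lambda)$ on $|k|\le\Lambda$. One integration by parts therefore bounds the time integral of these terms by $N^{-2+o(1)}$. Altogether,
$$Z(t)\le N^{-2+o(1)}+\int_0^t\big(C\gamma^{1-\theta}Z+N^{1+o(1)}Z^2\big)\,dt'.$$
Since $|I_j|=\gamma^{\theta-1}$, a continuity argument gives (a). With the wider band, the same proof has $1$ in place of $\gamma^{1-\theta}$.

(b) Let $\ell(k)$ be the word length of $k\in\mathbb Z$, with generators $\pm1$ and the frequencies of $\Gamma$ with both signs. Then $\varpi=\min(1,\ell/\Lambda)^p$ is a weight. It satisfies $\varpi\le m$, and $\varpi=\Lambda^{-p}$ on $\Gamma$. Hence $\|\varpi w(0)\|\lesssim N^{-10}$.

Listed triads, and triads of size below $\Lambda^{1/2}$ or above $N^{100}$, contribute $O(N^{-10})$ to $\varpi R(y,y)$. In all other resonant triads both inputs satisfy $K|y|\lesssim\gamma^{1-\theta}$, by (11) or by the bound on $Z$. With (7) we get
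$$\partial_t\|\varpi y\|\lesssim\gamma^{1-\theta}\|\varpi y\|+N^{-10}.$$
Thus $\|\varpi w\|\lesssim N^{-10}$ on $I_j$. By Lemma 6, $\ell(k)\ge\Lambda/2$ when $\Lambda/2\le|k|\le2H$. ∎

## 5. A high triad acts as a mean

Define
$$g_j(t)=\frac1{1-\alpha}\Bigg(\sum_{(v,k)\in\Gamma}\frac{|v_k|^2}{k^2}-\sum_{(u,k)\in\Gamma}\frac{|u_k|^2}{k^2}\Bigg),$$
where both signs of $k$ are summed. By (11), $|g_j|\lesssim\gamma^{2\theta}A^2N^{-2}$.

Let $S(u,v)=(0,-v_x)$. Adding $gSw$ to the equation amounts to replacing $\beta$ by $\beta+g$.

**Lemma 8.** For every admissible solution there is a real state $W(t)$, $t\in I_j$, supported in $|k|\le\Lambda$, such that in $\ell^2$
$$W=P_{\le\Lambda}w+O(N^{-4.1}),\qquad(\partial_t-i\omega)W=\mathcal N(W,W)+g_jSW+O(N^{-4.1}).$$

*Proof.* Write $W_0=(U,V)=P_{\le\Lambda}w$ and $w^h=(u^h,v^h)=P_{\ge H}w$. By Lemma 7 and (11),
$$w=W_0+w^h+O(N^{-10}),\qquad\|w^h\|\le N^{-1+o(1)},\qquad\|w^h-w^\Gamma\|\le N^{-2+o(1)}.$$

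For functions of time, write $f\equiv0$ if $f=\dot F_1+F_2$ with $|F_1|+|F_2|\le N^{-9/2+C\varepsilon}$. This property survives convolution with $U$ or $V$, whose time derivatives have $\ell^1$ norm $O(\Lambda^3)$. It also survives multiplication by $O(\Lambda^3)$ constants. In all the steps below $C\le20$.

*Mixed products.* Let $\xi+\eta=k$, with $|k|\le2\Lambda$ and $|\xi|,|\eta|\ge H$. Put
$$\Omega=\xi^3+\alpha\eta^3-\beta\eta=(1-\alpha)\xi^3\big(1+O(\Lambda/H)\big).$$
The equation gives
$$u_\xi v_\eta=\frac{\partial_t(u_\xi v_\eta)}{i\Omega}+\frac\xi{2\Omega}(v*v)_\xi\,v_\eta+\frac\eta\Omega\,u_\xi\,(u*v)_\eta.\tag{13}$$
Above frequency $H$, both convolutions have norm at most $N^{-1+o(1)}$. Multiplying (13) by $\xi^{-1}$ or $\xi^{-2}$ and summing, we get
$$\big((u^h/\xi)*v^h\big)_k\equiv0,\qquad\big((u^h/\xi^2)*v^h\big)_k\equiv0.\tag{14}$$
The same holds with the multiplier $\eta^{-1}$.

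Now sum (13) with no multiplier, for $|k|\le\Lambda$. We make four simplifications.

- The first term is $\equiv0$.
- We replace $\xi/\Omega$ by $1/((1-\alpha)\eta^2)$, and $\eta/\Omega$ by $-1/((1-\alpha)\xi^2)$. The cost is $\Lambda H^{-3}N^{-2+o(1)}$.
- Terms with three high factors are $O(\|w^h/k^2\|_1\|w^h\|^2)\le H^{-3/2}N^{-3+o(1)}$.
- By Lemma 7(b), we may drop the restriction that the inner convolution has frequency at least $H$.

This leaves
$$(1-\alpha)(u^h*v^h)_k\equiv\Big(V*v^h*\frac{v^h}{\eta^2}-V*u^h*\frac{u^h}{\xi^2}-U*v^h*\frac{u^h}{\xi^2}\Big)_k.$$
The last term is $\equiv0$ by (14). In the first two, replace $w^h$ by $w^\Gamma$, at a cost $H^{-2}N^{-3+o(1)}$. By Lemma 6, the two high frequencies must then cancel exactly. Thus
$$(u^h*v^h)_k\equiv g_jV_k.\tag{15}$$

*The product $v^h*v^h$.* Let $0<|k|\le\Lambda$ and $\varphi_\xi=v^h_\xi/\xi$. For $\xi+\eta=k$ we have $\omega(v,\xi)+\omega(v,\eta)=\omega(v,k)-3\alpha k\xi\eta$. Together with Lemma 7(b), this gives
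$$3i\alpha k\,(v^h*v^h)_k=-\big(\partial_t-i\omega(v,k)\big)(\varphi*\varphi)_k-2i(\varphi*u*v)_k+O(N^{-10}).$$
For $0<|l|\le2\Lambda$, Lemma 6 gives $|(\varphi*\varphi)_l|\le H^{-2}N^{-3+o(1)}$. So the first term on the right is $\equiv0$. At frequency $k$, up to $O(N^{-10})$,
$$\varphi*u*v=U*(\varphi*v^h)+V*(\varphi*u^h)+\varphi*u^h*v^h.$$
The first summand is $\equiv0$ because $(\varphi*v^h)_l=\frac l2(\varphi*\varphi)_l$. The second is $\equiv0$ by (14) with the multiplier $\eta^{-1}$. In the third, the part with all three factors in $\Gamma$ vanishes by Lemma 6, and the rest is at most $H^{-1/2}N^{-4+o(1)}$. Hence
$$k\,(v^h*v^h)_k\equiv0.\tag{16}$$

By Lemma 7(b), $(\partial_t-i\omega)W_0=\mathcal N(W_0,W_0)+P_{\le\Lambda}\mathcal N(w^h,w^h)+O(N^{-9})$. By (15) and (16), the middle term equals $g_jSW_0+\dot F_1+F_2$. Here $F_1,F_2$ are real states supported in $0<|k|\le\Lambda$, of norm $O(N^{-4.4})$. Take $W=W_0-F_1$. ∎

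Next we show that $g_j$ moves in a definite direction when the daughters grow.

**Lemma 9.** If $w$ is admissible and $c_j=1$, then on $I_j$
$$\pm N^2A^{-2}\big(g_j(t)-g_j(0)\big)\ge c\,|\zeta_1(y(t))|^2-C\gamma^{-1/2}.$$
The sign depends only on $\alpha$.

*Proof.* By (12), we may replace $w$ by $y$ in $g_j$. In this proof $u_n,v_a$ denote coordinates of $y$, and $\Delta$ denotes change since time $0$.

On $I_j$, the term $G$ and the unlisted triads change the squared moduli of the modes in $\Gamma$ by a total of $O(\gamma^{\theta-1}A^2)$. This follows from (11) and the bound on $Z$ in Lemma 7. Applying (4) to the listed triads gives
$$\Delta g_j=-\frac2{1-\alpha}\sum_{\text{listed }(a',b')}\Big(\frac{a'}{b'}+\frac{b'}{a'}+3\Big)\frac{\Delta|u_{n'}|^2}{n'^2}+O(\gamma^{3\theta-1}A^2N^{-2}).$$
Each bracket equals $\kappa+3+o(1)$. This is nonzero precisely because $\alpha\ne\frac14$.

Suppose $\alpha<1$. Every $|u_{n'}(0)|^2$ is $O(A^2/\gamma)$, so all terms have the same sign up to the allowed error. The term of triad $j$ gives the claim, since $x_1=u_n$.

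Suppose $\alpha>1$, and take all frequencies positive. For $(v,c)\in\Gamma$, consider
$$\frac{|v_c|^2}c+\sum\frac{|u_{n'}|^2}{n'},$$
where the sum is over listed triads containing $(v,c)$, with multiplicity. By (4), this changes by $O(\gamma^{2\theta-1}A^2/N)$.

Taking $c\notin\{a,b\}$ shows that $|u_{n'}|^2\lesssim\gamma^{3\theta-1}A^2$ for every listed triad other than triad $j$. Taking $c=a$ then shows that $\Delta|u_n|^2=-c'|v_a(t)|^2+O(\gamma^{4\theta-1}A^2)$, with $c'\approx1$. Since $x_1=v_a$, the claim follows. ∎

## 6. A quiet solution

Let $\Psi_j(\tau)$ be the state supported on the daughters of triad $j$, with $\zeta^+=0$ and $\zeta^-=i\gamma^{-1/2}e^{-\tau}$.

**Lemma 10.** For every $J$ there are $\lambda_{j_0},\dots,\lambda_J$ such that the solution with all $c_j=1$ satisfies, for each $j_0\le j\le J$ and $t\in I_j$,
$$P_{\ge N/\gamma}\,y=\Pi+\Psi(\gamma t)+O(\gamma^{-0.7}A).\tag{17}$$
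In particular, $N^2A^{-2}|g_j(t)-g_j(0)|\lesssim\gamma^{-1/2}$ on $I_j$.

*Proof.* For arbitrary $\lambda=(\lambda_j)$, put $q=P_{\ge N/\gamma}y-\Pi$. Then $\partial_\tau q=\mathcal Lq+f$, where
$$\gamma f=P_{\ge N/\gamma}\big(R(y-\Pi,y-\Pi)+e^{-i\omega t}G(w)\big).$$
By (11), the term $G$ and the triads of size comparable to $N/\gamma$ contribute $O(A)$. Triads of larger dyadic size $K\le N^{100}$ contribute $O\big(K\min(\|q\|,AN^2/K^2)^2\big)$. Summing over $K$,
$$\|f\|/A\lesssim\gamma^{-1}+(\|q\|/A)^{3/2}.\tag{18}$$
By (12), $q(0)=\psi_j(\lambda_j)-\Pi+O(A^2)$. So $\zeta^+(q(0))=\lambda_j+r_j(\lambda)$ with $r_j=O(A)$.

Let $\chi_j$ be the radial retraction onto the disc of radius $\gamma_j^{-0.7}$. The map
$$\lambda\longmapsto\Big(-r_j(\lambda)-\int_0^{\gamma_j^\theta}e^{-\tau}\chi_j\big(\zeta^+(f_j(\tau))\big)\,d\tau\Big)_{j_0\le j\le J}$$
is continuous. It maps the product of the sets $|\lambda_j|\le\gamma_j^{-1/2}$ into itself. By Brouwer's theorem it has a fixed point, which we now use.

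Fix $j$ and a large constant $C_1$. While $\|q\|\le C_1\gamma^{-1/2}A$, (18) gives $\|f\|\lesssim\gamma^{-3/4}A$. So $\chi_j$ has acted as the identity up to that time. The fixed point equation then gives
$$\zeta^+(q(\tau))=-\int_\tau^{\gamma^\theta}e^{\tau-\tau'}\chi_j\big(\zeta^+(f(\tau'))\big)\,d\tau'=O(\gamma^{-0.7}).$$
Duhamel's formula gives $|q-\Psi|_\perp\lesssim\gamma^{\theta-3/4}=o(\gamma^{-0.7})$. These bounds improve the assumed bound on $q$. Hence they hold for all $\tau\le\gamma^\theta$, which is (17). ∎

## 7. The cascade

Let $w$ be the solution of Lemma 10. Let $\tilde w$ have the same data, except that $c_J=0$. Put
$$h_j=N_j^2A_j^{-2}(\tilde g_j-g_j).$$
Consider the following two statements. The first says that triad $j$ has shifted the mean. The second says that its daughters have grown.
$$(\mathrm S_j)\qquad\Big|\int_0^{\log\gamma_{j-1}}e^{-2\tau}h_j(\tau/\gamma_{j-1})\,d\tau\Big|\ge\gamma_{j-1}^{-\theta}.$$
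$$(\mathrm D_j)\qquad|\zeta_1(\tilde y(t))|\ge\eta\ \text{ on triad $j$, for some }t\le t_j.$$

**Proposition 11.** There is $\eta>0$, independent of $j$ and $J$, such that $(\mathrm D_j)$ holds for all $j_0\le j<J$.

We prove $(\mathrm S_J)$, and then the implications $(\mathrm S_{j+1})\Rightarrow(\mathrm D_j)\Rightarrow(\mathrm S_j)$.

### Proof of $(\mathrm S_J)$

By (10), $\tilde g_J=O(N_J^{-10})$. The pump dominates $g_J(0)$, so $|g_J(0)|\approx A_J^2N_J^{-2}$. By Lemma 10, $h_J$ is within $O(\gamma_J^{-1/2})$ of a constant of modulus $\approx1$. This gives $(\mathrm S_J)$.

### Proof that $(\mathrm D_j)$ implies $(\mathrm S_j)$ for $j<J$

We have $\tilde g_j(0)=g_j(0)$. Lemmas 9 and 10 therefore give
$$\pm h_j\ge c|\zeta_1(\tilde y)|^2-C\gamma_j^{-1/2}\quad\text{on }I_j.$$
By (6) and (11), $|\partial_t\zeta_1(\tilde y)|\lesssim\gamma_j$. So $|\zeta_1(\tilde y)|\ge\eta/2$ on an interval of length $\gtrsim\eta/\gamma_j$. By (8), this interval lies in $[0,1/\gamma_{j-1}]$.

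The integral in $(\mathrm S_j)$ thus has modulus at least $c\eta^3\gamma_{j-1}/\gamma_j-C\gamma_j^{-1/2}$. Since $\gamma_{j-1}/\gamma_j=\gamma_{j-1}^{-\theta/2}$, this proves $(\mathrm S_j)$.

### Proof that $(\mathrm S_{j+1})$ implies $(\mathrm D_j)$

A subscript $+$ refers to level $j+1$, and unmarked quantities refer to level $j$. We work on $[0,t_j]\subset I_j\cap I_{j+1}$.

**Step 1: the difference equation.** Let $W,\tilde W$ be given by Lemma 8 at level $j+1$. Put
$$q=e^{-i\omega t}Y(W)-\Pi,\qquad d=e^{-i\omega t}\big(Y(\tilde W)-Y(W)\big).$$
These are supported in $|k|\le4\Lambda_+$. They differ from $y-\Pi$ and $\tilde y-y$ by $O(A_+)$. Also $\|d\|\approx\|\tilde W-W\|$. Define
$$D_\perp=|d|_\perp,\qquad D=|\zeta^+(d)|+D_\perp\approx\|d\|/A,$$
$$\mu=\frac{NA_+^2}{\gamma N_+^2}=N_+^{-4+o(1)},\qquad\mu'=\gamma^{3\theta}\mu,\qquad h(\tau)=h_{j+1}(\tau/\gamma).$$
Then $\tilde g_+-g_+=\mu\gamma h/N$ and $\mu|h|\lesssim\mu'$. The two data agree on $|k|\le\Lambda_+$, so $D(0)\le\mu/\gamma$.

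Apply (6) to $W$ and $\tilde W$, and subtract. We use three estimates.

- By (10), $\|SW\|\lesssim\gamma$. Also $Y'(W)SW=SW+O(1)$. Indeed, $B_1$ absorbs the derivative in $S$, and the $B_2$ terms are $O(\sum_KK^{1-2\sigma})$ by (5).
- We have $|\tilde g_+|\,\|Y'(\tilde W)S\tilde W-Y'(W)SW\|\lesssim|\tilde g_+|\Lambda_+\|d\|\le\|d\|$.
- By (10), $|kd_k|\lesssim\gamma N/|k|+1$ for $|k|\ge N$. For all $k$, $|kd_k|\lesssim\gamma D|k|/N$. So (2) gives $\|R(d,d)\|\lesssim(\gamma D^{1/2}+1)\|d\|$ when $D\le1$.

Put $\mathcal M=2\gamma^{-1}R(q,\cdot)$. While $D\le1$, we obtain
$$\partial_\tau d=\mathcal Ld+\mathcal Md+\frac{\mu h}Ne^{-i\omega t}SW+A\cdot O\big(\gamma^{-1}(D+\mu')+D^{3/2}\big).\tag{19}$$

We next bound $\mathcal M$. For $|k|<N/\gamma$, (10) gives $|kq_k|\lesssim\gamma_{j-1}\le\gamma^{1-\theta/3}$. For $N/\gamma\le|k|\le N\gamma^{1/4}$, (17) gives $|kq_k|\lesssim\gamma^{3/4}$. For larger $k$, (10) gives the same bound. Hence $\|\mathcal M\|\lesssim\gamma^{-\theta/3}$.

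The entries of $\mathcal M$ with input or output in triad $j$ involve $q$ only at frequencies comparable to $N$. There $q=\Psi+O(\gamma^{-0.7}A)$. So (19) gives
$$|\partial_\tau\zeta^+(d)-\zeta^+(d)|\lesssim\gamma^{-1/2}D+D^{3/2}+\mu',\tag{20}$$
$$\partial_\tau D_\perp\lesssim\gamma^{-\theta/3}D_\perp+(\gamma^{-1/2}e^{-\tau}+\gamma^{-0.7})D+D^{3/2}+\mu'.\tag{21}$$

**Step 2: the shift of the mean excites the unstable direction.** Let $\tau\le\tau_1:=\log\gamma$. While $D\le\gamma^{-2}$, (20) and (21) give
$$\partial_\tau D\le(1+C\gamma^{-\theta/3})D+C\mu'.$$
Hence $D\lesssim\mu'e^\tau$. This is far below $\gamma^{-2}$, so the bound holds on all of $[0,\tau_1]$. Inserting it in (21) gives
$$D_\perp(\tau_1)\lesssim\mu'(\tau_1+\gamma^{0.3})\lesssim\mu\gamma^{0.33}.\tag{22}$$

Let $k_l^v=k_l$ if $x_l$ is a $v$-mode, and $k_l^v=0$ otherwise. Then $S$ multiplies $x_l$ by $-ik_l^v$. On triad $j$, (12) and (17) give $e^{-i\omega t}W=\Pi+\Psi+O(\gamma^{-0.7}A)$. Using (9), we read off from (19) that
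$$\partial_\tau\zeta^+(d)=\zeta^+(d)+\gamma^{-1/2}e^{-\tau}\Big(\operatorname{Im}X(d)+\frac{k_1^v+k_2^v}{2N}\mu h\Big)+O(\gamma^{-0.7}\mu'e^\tau),$$
$$\partial_\tau\operatorname{Im}X(d)=-\frac{k_0^v}N\mu h+O(\gamma^{-1/2}\mu'e^\tau).$$
Set $\mathcal E=e^{-\tau}\zeta^+(d)+\frac12\gamma^{-1/2}e^{-2\tau}\operatorname{Im}X(d)$. In its derivative the terms in $\operatorname{Im}X(d)$ cancel, leaving
$$\partial_\tau\mathcal E=\frac{k_1^v+k_2^v-k_0^v}{2N}\,\gamma^{-1/2}\mu\,e^{-2\tau}h+O(\mu\gamma^{-0.67}).$$
The numerator equals $\pm n$, which is the derivative of the phase with respect to the mean. Its modulus is comparable to $N$.

Integrating and using $(\mathrm S_{j+1})$ gives $|\mathcal E(\tau_1)|\gtrsim\mu\gamma^{-0.51}$. The second summand of $\mathcal E(\tau_1)$ is $O(\mu/\gamma)$. Therefore
$$|\zeta^+(d(\tau_1))|\gtrsim\mu\gamma^{0.49}.\tag{23}$$

**Step 3: growth.** By (22) and (23), at time $\tau_1$ we have
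$$D_\perp\le\tfrac12|\zeta^+(d)|,\qquad|\zeta^+(d)|\ge\mu\gamma^{0.4}.\tag{24}$$
Choose $\eta_0>0$ small, depending only on the constants in (20) and (21). While $D\le\eta_0$ and (24) holds,
$$\partial_\tau|\zeta^+(d)|\ge\tfrac12|\zeta^+(d)|,\qquad\partial_\tau D_\perp\le\tfrac1{10}|\zeta^+(d)|.$$
So (24) persists, and $D$ reaches $\eta_0$ by the time $\tau_1+2\log(1/\mu)=O(\log N_+)$. By (8), this is before $\gamma t_j$.

At that moment $|\zeta^+(d)|\ge\frac23\eta_0$ and $|\zeta^-(d)|\le\frac12|\zeta^+(d)|$. Hence $|\zeta_1(d)|\ge\eta_0/6$. Since $\zeta_1(y)=O(\gamma^{-1/2})$, statement $(\mathrm D_j)$ holds with $\eta=\eta_0/7$. This proves Proposition 11. ∎

## 8. Proof of Theorem 1

**Compactness.** Admissible solutions are bounded in $L^\infty([0,T_0];H^s)$ for each $s<1$. We check that they are also bounded in $C^s$.

For $N_j^{1/2}\le K\le N_j^{4/3}$, use Lemma 7(a) with the wider band. It gives
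$$\|P_{\sim K}w\|_1\lesssim\|P_{\sim K}w^\Gamma\|_1+K^{1/2}N_j^{-2+o(1)}\le K^{-1+o(1)}.$$
For $N_j^{4/3}\le K\le N_{j+1}^{1/2}$, (10) gives $\|P_{\sim K}w\|_1\lesssim K^{1/2}(K^{-p/4}+A_{j+1})\lesssim K^{-1}$. These two bounds give the $C^s$ bound.

The time derivatives are bounded in $H^{-3}$. By Arzelà–Ascoli and interpolation, admissible solutions are precompact in $C([0,T_0];H^s\cap C^s)$ for every $0<s<1$. Their limits solve (1) and conserve $L^2$.

**The datum.** Let $\lambda^J$ be given by Lemma 10. Pass to a subsequence of $J$ along which $\lambda_j^J\to\lambda_j$ for every $j$. Put
$$w_0=w_*+\sum_{j\ge j_0}\psi_j(\lambda_j).$$
For $c\in[0,1]$, let $w^{J,c}$ be the admissible solution with parameters $\lambda^J$, with $c_J=c$, and with $c_j=1$ for $j<J$. We have $\|\psi_j\|_{H^s}\lesssim\gamma_jN_j^{s-1}$. Hence $w^{J,c}(0)\to w_0$ in every $H^s$ with $s<1$, uniformly in $c$.

**A continuum of solutions.** Given $T\le T_0$, fix $j\ge j_0$ with $t_j\le T$. Using the coordinate $\zeta_1$ of triad $j$, define the continuous functional
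$$\Phi(w)=\max_{0\le t\le t_j}|\zeta_1(w(t))|.$$
Let $J>j$. By (12), Lemma 10 and Proposition 11,
$$\Phi(w^{J,1})\le\eta/4,\qquad\Phi(w^{J,0})\ge\eta/2.$$
So for each $x\in[\eta/4,\eta/2]$ there is $c=c(J,x)$ with $\Phi(w^{J,c})=x$. A subsequential limit as $J\to\infty$ is a solution with datum $w_0$ and $\Phi=x$. Different values of $x$ give solutions that differ on $[0,T]$.

**Density.** The trigonometric polynomial $w_*$ was arbitrary, and $\|w_0-w_*\|_{H^s}\to0$ as $j_0\to\infty$ for each $s<1$. Adding $\beta$ back to $u$ completes the proof. ∎
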